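\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathfrak{J}}

\begin{document}

\title[Isometric actions on $\CAT$ cube complexes]{Kazhdan groups have fixed points for all isometric actions on $\CAT$ cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Izeki--Nayatani invariant of a $\CAT$ cube complex is zero, and that a group with property (T) fixes a point whenever it acts isometrically on the completion of such a complex. The dimension is arbitrary, and the action need not preserve the cubes.
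\end{abstract}

\maketitle

\section{Introduction}

Niblo and Reeves \cite{NR} showed that property (T) forces a fixed point for actions on $\CAT$ cube complexes that preserve the cubes. Their proof uses the permutation action on hyperplanes, which a general isometry does not provide. Fujiwara and Toyoda \cite{FT} treated general isometries for the random groups of Gromov's graph model \cite{G}. Their tool was the invariant $\delta(Y)\in[0,1]$ of a complete $\CAT$ space $Y$, due to Izeki and Nayatani \cite{IN} and recalled in Definition \ref{def-delta}.

\begin{theorem}[Fujiwara--Toyoda \cite{FT}]\label{FT}
\begin{enumerate}
\item Every complete $\CAT$ cube complex has $\delta\le 1/2$.
\item For a sequence of expanders of minimal degree at least $2$ and sufficiently large girth, the associated random group has, with high probability, a fixed point in every isometric action on a complete $\CAT$ cube complex.
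\end{enumerate}
\end{theorem}

Part (2) follows from part (1) and a theorem of Izeki, Kondo and Nayatani \cite{IKN}. To our knowledge the constant $1/2$ has not been improved since. We bring both parts to their optimal form.

Throughout, cubes are unit Euclidean cubes, and a cube complex $X$ carries its path metric $d$. It may be infinite dimensional, locally infinite and incomplete. We write $\overline X$ for its metric completion.

\begin{theorem}\label{zero}
For every $\CAT$ cube complex $X$ we have $\delta(\overline X)=0$.
\end{theorem}

Thus $\delta$ takes the same value on cube complexes as on Hilbert spaces, trees and Hadamard manifolds. This alone gives no fixed point theorem for all Kazhdan groups, as lattices in $\mathrm{Sp}(n,1)$ acting on quaternionic hyperbolic space show. A separate argument proves the following.

\begin{theorem}\label{fixed}
A countable group has property {\rm (T)} if and only if each of its isometric actions on the completion of a $\CAT$ cube complex has a common fixed point.
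\end{theorem}

The groups in Theorem \ref{FT}(2) have property (T) with high probability \cite{S,IKN}, so that statement is a special case. Other models of random groups are covered as well. In the density model with a fixed number $n\ge2$ of generators, Oppenheim \cite[Theorem 1.1]{O} proved that property (T) holds asymptotically almost surely (a.a.s.) at every density above $1/4$. At every density below $1/4$, Ashcroft \cite{A} constructed a.a.s.\ an action with unbounded orbits on a finite dimensional $\CAT$ cube complex. Together with Theorem \ref{fixed}, these results give a sharp threshold.

\begin{corollary}
At every density above $1/4$, a random group a.a.s.\ has a fixed point in every isometric action on the completion of a $\CAT$ cube complex. This fails at every density below $1/4$.
\end{corollary}

Fujiwara and Toyoda also asked whether every complete $\CAT$ cube complex embeds uniformly (that is, coarsely) in a Hilbert space. The answer is yes, by the elementary Lemma \ref{coarse}, which may be known to specialists. What we need for Theorem \ref{fixed} is an embedding that respects all isometries. Put
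\[
\psi(t)=\sqrt{1+t^2}-1 .
\]

\begin{theorem}\label{embed}
Let $X$ be a $\CAT$ cube complex. There are a real Hilbert space $\mathcal H$, an affine isometric action of $\Isom(\overline X)$ on $\mathcal H$, and an equivariant map $F:\overline X\to\mathcal H$ such that
\[
\tfrac13\,\psi(d(x,y))\le\|F(x)-F(y)\|^2\le d(x,y)^2
\qquad(x,y\in\overline X).
\]
\end{theorem}

At large distances $\|F(x)-F(y)\|$ is therefore at least a constant times $d(x,y)^{1/2}$. The exponent is best possible already for the Cayley tree of a free group of rank two, because equivariant compression greater than $1/2$ implies amenability \cite{GK}.

The closest earlier work on non-cubical isometries is by Bregman \cite{B}. For a locally finite, finite dimensional $\CAT$ cube complex with such an isometry, he found a subcomplex having a Euclidean space or a singular square-tiled plane as a factor. The same two kinds of spaces occur in Proposition \ref{types}. Here we partition all the hyperplanes in an isometry-invariant way, and we do so without finiteness assumptions.

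Finally, Theorem \ref{zero} determines Wang's nonlinear spectral gap, which \cite{FT} located within a factor of $2$.

\begin{corollary}\label{gap}
If $G$ is a finite connected graph and $X$ is a $\CAT$ cube complex, both with more than one vertex, then $\lambda_1(G,\overline X)=\lambda_1(G)$.
\end{corollary}

Section \ref{sec-prelim} recalls $\delta$ and the coordinates on a cube complex. Theorem \ref{zero} is proved in Section \ref{sec-delta}. Section \ref{sec-affine}, which is independent of Section \ref{sec-delta}, compares different cube structures on one metric space. Theorems \ref{embed} and \ref{fixed} are proved in Section \ref{sec-fixed}, and Corollary \ref{gap} in Section \ref{sec-wang}.

\section{The invariant $\delta$ and coordinates on cube complexes}\label{sec-prelim}

For general facts on $\CAT$ spaces we refer to \cite{BH}.

\begin{definition}[\cite{IN}]\label{def-delta}
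Let $Y$ be a complete $\CAT$ space. Let $\mu$ be a probability measure with positive masses $m_1,\dots,m_n$ at distinct points $p_1,\dots,p_n$, where $n\ge2$, and let $b$ be its barycenter. Then $\delta(\mu)$ is the infimum of
\[
\frac{\|\sum_i m_i\phi_i\|^2}{\sum_i m_i\|\phi_i\|^2}
\]
over all vectors $\phi_i$ in a Hilbert space with $\|\phi_i\|=d(p_i,b)$ and $\|\phi_i-\phi_j\|\le d(p_i,p_j)$. The supremum of $\delta(\mu)$ over all such $\mu$ is $\delta(Y)$.
\end{definition}

For a flag complex $L$ with vertex set $V$, the \emph{orthant space} $O(L)$ consists of the vectors in $[0,\infty)^V$ whose support is empty or a simplex. With its path metric it is a $\CAT$ cone. If $L'$ is a full subcomplex, then $O(L')$ is convex, since it is the image of a $1$-Lipschitz retraction.

Let $X$ be a $\CAT$ cube complex and $W(X)$ its set of hyperplanes. Each $h\in W(X)$ has a coordinate $u_h:X\to[0,1]$. This function is affine on cubes, equals $1/2$ on $h$, and equals $0$ or $1$ at a vertex according to the side of $h$ containing it. We normalize all $u_h$ to vanish at a base vertex. We use the following standard facts; see \cite{Sa,R}, \cite[\S2]{CS} and, for infinite dimensional complexes, the appendices of \cite{L}.

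\begin{enumerate}[(C1)]
\item Every finite set lies in a finite convex subcomplex, and geodesics are piecewise linear. Each $u_h$ is monotone along geodesics. The set $\{0<u_h<1\}$ is convex and isometric to $(0,1)\times h$, with first coordinate $u_h$.
\item For $h\neq k$, the image of $(u_h,u_k)$ is the unit square if $h$ and $k$ cross, and is a union of two adjacent sides of the square otherwise. The coordinates identify $X$ with the set of finitely supported vectors in $[0,1]^{W(X)}$ all of whose pairs of coordinates lie in these images.
\item Keeping only the coordinates in $J\subset W(X)$ maps $X$ onto a $\CAT$ cube complex $X_J$, the \emph{restriction quotient}. Its hyperplanes are indexed by $J$ and cross exactly when they cross in $X$. Every cube of $X_J$ is the image of a cube of $X$.
\item Let $z$ be interior to an $n$-cube with link $L$. A small ball about $z$ is isometric to a ball about the origin of $\R^n\times O(L)$. Call a hyperplane \emph{present at $z$} if it meets a cube containing $z$. Up to signs and constants, the coordinates of $\R^n\times O(L)$ are the $u_h$ with $h$ present at $z$.
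\end{enumerate}

The kernel in the next lemma is the one used on vertices in \cite{NR} and on tangent cones in \cite{FT}.

\begin{lemma}\label{coarse}
The kernel $\kappa_X(x,y)=\sum_{h\in W(X)}(u_h(x)-u_h(y))^2$ satisfies
\[
\psi(d(x,y))\le\kappa_X(x,y)\le d(x,y)^2 .
\]
In particular the coordinates extend to a uniform embedding of $\overline X$ in $\ell^2(W(X))$, with the same bounds.
\end{lemma}

\begin{proof}
The coordinate map is isometric on cubes, which gives the upper bound. Fix $x,y\in X$, write $\kappa=\kappa_X(x,y)$, and let $P$ be the finite set of $h$ with $u_h(x)\ne u_h(y)$. Replacing some $u_h$ by $1-u_h$, assume that $u_h(x)<u_h(y)$ for all $h\in P$.

Define a strict partial order on $P$ by declaring $h<k$ if $u_k>0$ implies $u_h=1$ throughout $X$. By (C2), distinct incomparable elements cross. If $h<k$, then $u_h(y)=1$ and $u_k(x)=0$. Hence every element of a chain other than the first and the last contributes $1$ to $\kappa$. The largest size $m$ of a chain is thus at most $\kappa+2$.

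Let $P_j$ be the set of $h\in P$ for which the longest chain ending at $h$ has $j$ elements. Starting from $x$, move the coordinates in $P_1$ linearly to their values at $y$, then those in $P_2$, and so on. This path stays in $X$ by (C2). Indeed, if $h<k$, then $u_k$ leaves $0$ only after $u_h$ has reached $1$; and a pair involving a coordinate outside $P$ takes only values that it also takes on the geodesic $[x,y]$. Each of the $m$ steps is a segment in a cube. By the Cauchy--Schwarz inequality, $d(x,y)^2\le m\kappa\le\kappa(\kappa+2)$, which is the lower bound.
\end{proof}

\section{Vanishing of $\delta$ on tangent cones of cube complexes}\label{sec-delta}

The bound in \cite{FT} comes from a single embedding of the tangent cone. We instead let the vectors depend on the measure, and find them by convex duality.

Let $L$ be a finite flag complex with vertex set $V$, and let $O=O(L)\subset\R^V$. For $x,y\in O$ put
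\[
\langle x,y\rangle_O=\tfrac12\big(|x|^2+|y|^2-d(x,y)^2\big).
\]
The Euclidean inner product is written $x\cdot y$.

\begin{lemma}\label{fold}
Let $y\in O$ have nonempty support $S$. There is a $1$-Lipschitz map $P:O\to\R^V$ with the following properties.
\begin{enumerate}
\item $|P(x)|=|x|$ and $P(x)\cdot y=\langle x,y\rangle_O$.
\item For $a\in S$, we have $P_a(x)=x_a$ if $x_a>0$, and $P_a(x)\le0$ if $x_a=0$.
\item For $a\notin S$, either $P_a(x)=x_a$ for all $x$, or $P_a\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma:[0,1]\to O$ be the geodesic from $y$ to $x$. For small $t$ it has the form $y+tv$, and we set $P(x)=y+v$. The logarithm map $x\mapsto v$ into the tangent cone $\R^S\times O(\lk S)$ at $y$ is $1$-Lipschitz. So is the inclusion of this cone in $\R^V$. Hence $P$ is $1$-Lipschitz.

A geodesic in a cone lies in a flat sector or on a line through the origin. Therefore $|\gamma(t)|^2$ is a polynomial in $t$, necessarily $|y+tv|^2$. Taking $t=1$ gives $|P(x)|=|x|$. Since $|P(x)-y|=d(x,y)$, we obtain (1).

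Suppose that $S\cup\{a\}$ is a simplex and $x_a>0$. Then $x$ and $y$ lie in the orthant space of the star of $a$, which is convex and isometric to $[0,\infty)\times O(\lk a)$. So $\gamma_a$ is affine and $P_a(x)=x_a$.

Suppose that $x_a=0$. The $a$-th coordinate is the distance to a convex set, so $0\le\gamma_a(t)\le(1-t)y_a$. This gives $P_a(x)\le0$, with equality if $a\notin S$.

Lastly, if $S\cup\{a\}$ is not a simplex, then $\gamma_a(t)=0$ for small $t$, and $P_a\equiv0$.
\end{proof}

\begin{proposition}\label{cone}
Let $x_1,\dots,x_n\in O$ and $m_1,\dots,m_n>0$, with $n\ge2$. Assume that
\begin{equation}\label{bar}
\sum_i m_i\langle x_i,y\rangle_O\le0\qquad\text{for all }y\in O.
\end{equation}
Then there are $\phi_1,\dots,\phi_n\in\R^n$ with
\[
|\phi_i|=|x_i|,\qquad|\phi_i-\phi_j|\le d(x_i,x_j),\qquad\sum_i m_i\phi_i=0 .
\]
\end{proposition}

\begin{proof}
We may assume that $\tau=\sum_i|x_i|^2$ is positive. Write $m=(m_i)$, and consider two sets of real symmetric matrices:
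\begin{align*}
\mathcal A&=\{A:\ A\text{ is positive semidefinite},\ Am=0,\ \tr A=\tau\},\\
\mathcal B&=\{A:\ A_{ii}=|x_i|^2,\ A_{ij}\ge\langle x_i,x_j\rangle_O\text{ for }i\ne j\}.
\end{align*}
A common element is the Gram matrix of the required vectors. Suppose that there is none. Both sets are nonempty, closed and convex, and $\mathcal A$ is compact. Hence some symmetric $Q$ satisfies
\[
\sup_{A\in\mathcal B}\tr(QA)<\min_{A\in\mathcal A}\tr(QA).
\]
The trace equals $\tau$ on both sets, so by adding a multiple of the identity to $Q$ we can make the minimum zero. Then $Q$ is nonnegative on $m^\perp$, the numbers $w_{ij}=-Q_{ij}$ for $i\ne j$ are nonnegative, and
\begin{equation}\label{neg}
\sum_{i,j}Q_{ij}\langle x_i,x_j\rangle_O<0 .
\end{equation}

Let $\Lambda$ be the complete graph on $\{1,\dots,n\}$, with edges of length $1$. Put $q_i=\sum_jQ_{ij}$. For a Lipschitz function $u:\Lambda\to\R$, define
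\[
\E(u)=\sum_{i<j}w_{ij}\int_{[i,j]}(u')^2+\sum_iq_iu(i)^2,
\qquad m(u)=\sum_im_iu(i).
\]
We have $\E(u)\ge\sum_{i,j}Q_{ij}u(i)u(j)$, so $\E(u)\ge0$ whenever $m(u)=0$. If $uv=0$ on $\Lambda$, then $u'v'=0$ almost everywhere, so $u$ and $v$ are orthogonal for $\E$. Testing on $m(v)u-m(u)v$ gives
\begin{equation}\label{disjoint}
m(v)^2\,\E(u)+m(u)^2\,\E(v)\ge0\qquad\text{if }uv=0 .
\end{equation}

Define $f:\Lambda\to O$ by sending $i$ to $x_i$ and each edge to a geodesic of constant speed. Its coordinates $f_a$ satisfy
\[
\sum_{a\in V}\E(f_a)=\sum_{i<j}w_{ij}\,d(x_i,x_j)^2+\sum_iq_i|x_i|^2,
\]
and this is the left side of \eqref{neg}. Thus $S=\{a:\E(f_a)<0\}$ is nonempty. For $a\in S$, the number $\alpha_a=m(f_a)$ is nonzero, hence positive. Distinct nonadjacent vertices $a,b$ have $f_af_b=0$, so by \eqref{disjoint} they cannot both lie in $S$. As $L$ is flag, $S$ is a simplex.

We apply Lemma \ref{fold} to the point $y$ with support $S$ and coordinates
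\[
y_a=-\E(f_a)/\alpha_a\qquad(a\in S).
\]
For $a\in S$, part (2) gives $P_a\circ f=f_a-g_a$, where $g_a$ is Lipschitz and $f_ag_a=0$. Put $\beta_a=m(g_a)$. By \eqref{disjoint}, $\E(g_a)\ge y_a\beta_a^2/\alpha_a$. Therefore
\[
\E(P_a\circ f)=\E(f_a)+\E(g_a)\ge y_a\frac{\beta_a^2-\alpha_a^2}{\alpha_a}\ge2y_a(\beta_a-\alpha_a).
\]
For $a\notin S$, part (3) gives $\E(P_a\circ f)\ge0$. Since $P$ is $1$-Lipschitz and preserves norms, we conclude that
\begin{align*}
\sum_{a\in V}\E(f_a)\ge\sum_{a\in V}\E(P_a\circ f)
&\ge2\sum_{a\in S}y_a(\beta_a-\alpha_a)\\
&=-2\sum_im_i\,P(x_i)\cdot y=-2\sum_im_i\langle x_i,y\rangle_O .
\end{align*}
The last expression is nonnegative by \eqref{bar}. This contradicts \eqref{neg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Take $p_i$, $m_i$ and $b$ as in Definition \ref{def-delta}, and suppose first that all $p_i$ lie in $X$. They lie in a finite convex subcomplex $K$, which also contains $b$. The tangent cone of $K$ at $b$ is an orthant space over a finite flag complex. Let $x_i$ be the image of $p_i$ under the logarithm map. Then $|x_i|=d(p_i,b)$ and $d(x_i,x_j)\le d(p_i,p_j)$, and the first variation formula at the barycenter gives \eqref{bar}. Proposition \ref{cone} provides admissible vectors in $\R^n$ with $\sum_im_i\phi_i=0$.

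In general, approximate the $p_i$ by points of $X$. The barycenters converge to $b$, and the corresponding vectors in $\R^n$ converge along a subsequence. The limit shows that $\delta(\mu)=0$.
\end{proof}

\section{Affine functions and change of cubulation}\label{sec-affine}

Let $Y$ be the completion of a $\CAT$ cube complex. A \emph{cubulation} of $Y$ is a dense convex subspace $X\subset Y$ with a $\CAT$ cube complex structure that induces its metric. The group $\Isom(Y)$ permutes the cubulations. We compare them by means of affine functions, that is, functions which are affine along every geodesic. The Hilbert space structure on such functions goes back, for general $\CAT$ spaces, to Lytchak and Schroeder \cite{LS}. In our case it can be seen directly.

\subsection*{Axes and blocks}
Let $X$ be a cubulation and $z\in X$. Identify a small ball about $z$ with a ball in $\R^n\times O(L)$ as in (C4), and let $t_a$ denote the coordinates of $O(L)$. An \emph{axis at $z$} is one of the following functions, taken up to sign and additive constants:
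\begin{itemize}
\item a coordinate of $\R^n$;
\item $t_a$, where $a$ is adjacent to all other vertices of $L$;
\item $t_a-t_b$, where each of $a,b$ is the only non-neighbor of the other.
\end{itemize}
(A vertex is not counted as its own non-neighbor.) One or two hyperplanes \emph{occur} in each axis, and no hyperplane occurs in two axes. A hyperplane occurring in an axis crosses every hyperplane present at $z$ that does not occur in that axis. If $z'$ is in the ball, then the axes at $z$ restrict to distinct axes at $z'$.

\begin{lemma}\label{local}
Modulo constants, the Lipschitz affine functions on this ball are the sums $\sum_\xi c_\xi\xi$ over the axes at $z$ with $\sum c_\xi^2<\infty$. The Lipschitz constant is $(\sum c_\xi^2)^{1/2}$.
\end{lemma}

\begin{proof}
An affine function is affine on each Euclidean piece. Up to a constant, it is therefore a linear function on $\R^n$ plus $\sum_ac_at_a$. If $a,b$ are distinct and nonadjacent, their rays form a geodesic, so $c_a=-c_b$.

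Suppose that $a$ has two non-neighbors $b,b'$. If these are nonadjacent, then $c_a=-c_b=c_{b'}=-c_a$. If they are adjacent, the ray of $a$ and the diagonal of their quadrant form a geodesic, so $c_a=-(c_b+c_{b'})/\sqrt2=\sqrt2\,c_a$. In both cases $c_a=0$. Thus only axes contribute. Finally, the axes are the coordinates on a product of lines and half-lines that splits off $\R^n\times O(L)$, and this gives the remaining assertions.
\end{proof}

For a nonempty open convex set $U\subset Y$, let $\Aff(U)$ be the Banach space of Lipschitz affine functions on $U$ modulo constants, normed by the Lipschitz constant. Its definition involves no cubulation. An \emph{$X$-axis of $U$} is an element whose germ at every point of $U\cap X$ is an axis.

\begin{lemma}\label{basis}
The space $\Aff(U)$ is a Hilbert space. For every cubulation $X$, the $X$-axes of $U$ form an orthonormal basis, up to signs. Restriction to a smaller nonempty open convex set is isometric and takes $X$-axes to $X$-axes.
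\end{lemma}

\begin{proof}
The set $U\cap X$ is convex and dense in $U$. Since geodesics depend continuously on their endpoints, Lipschitz affine functions on $U\cap X$ extend uniquely to $U$.

Let $f\in\Aff(U)$. Its expansion at $z\in U\cap X$, given by Lemma \ref{local}, restricts to its expansion at every nearby point. In particular the local Lipschitz constant is locally constant, and so equals $\|f\|$. Hence taking the germ at $z$ embeds $\Aff(U)$ isometrically in a Hilbert space.

Moreover, the signed axes with positive coefficient in $f$ form a covering space of $U\cap X$. This covering is trivial because $U\cap X$ is convex. Every axis in the expansion of $f$ at $z$ therefore continues to an $X$-axis of $U$, and $f$ is in the closed span of these. All the assertions follow.
\end{proof}

Form a graph on the axes of $U$ for \emph{all} cubulations, joining two axes if they are not orthogonal. A \emph{block} of $U$ is the closed span of a connected component. By Lemma \ref{basis}, $\Aff(U)$ is the orthogonal sum of its blocks. For each $X$, a block has an orthonormal basis consisting of $X$-axes.

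If $U'\subset U$, then blocks of $U$ restrict isometrically onto blocks of $U'$. To see this, let $\xi'$ be an $X$-axis of $U'$ which is not orthogonal to the restriction of some $f\in\Aff(U)$. Expanding $f$ in $X$-axes shows that $\xi'$ is the restriction of an $X$-axis of $U$. Thus components of the graph restrict to whole components.

\subsection*{Classes of hyperplanes}
From now on a \emph{hyperplane} may belong to any cubulation, and hyperplanes of different cubulations are regarded as distinct. For a hyperplane $h$, extend $u_h$ continuously to $Y$ and put $U_h=\{0<u_h<1\}$. This set is open and convex, and $u_h$ is one of its axes. Let $B_h$ be the block of $U_h$ containing $u_h$.

Suppose that $U_h\cap U_k\ne\emptyset$. The restrictions of $B_h$ and $B_k$ to this intersection are either equal or orthogonal. We write $h\sim k$ in the first case and $h\perp k$ in the second. A \emph{class} is an equivalence class for the relation generated by $\sim$. The Hilbert dimension of $B_h$ is constant on a class, and we call it the \emph{rank} of the class. It may be infinite. Isometries of $Y$ permute the classes.

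\begin{lemma}\label{test}
Let $s$ be a hyperplane, $X$ a cubulation and $z\in U_s\cap X$. Let $k\in W(X)$ be present at $z$. Then $k\sim s$ if $k$ occurs at $z$ in an $X$-axis belonging to $B_s$, and $k\perp s$ otherwise.
\end{lemma}

\begin{proof}
Choose $z'\in U_k\cap U_s\cap X$ close to $z$. Then $u_k$ is an axis at $z'$. It is the germ of an $X$-axis belonging to $B_s$ exactly when $k$ occurs in that axis at $z$.
\end{proof}

\begin{lemma}\label{product}
Let $h\in W(X)$ lie in a class of rank $r$. Put
\[
M=\{k\in W(X):k\sim h,\ k\ne h\},\qquad N=\{k\in W(X):k\perp h\}.
\]
Then the cube complex $h$ is the product $h_M\times h_N$ of its restriction quotients. Every vertex link of $h_M$ is a join of $r-1$ sets, each consisting of one or two points.
\end{lemma}

\begin{proof}
The hyperplanes of the complex $h$ are indexed by $M\cup N$. Suppose that some $k\in M$ and $l\in N$ do not cross. Choose such a pair separated by as few hyperplanes of $h$ as possible. A separating hyperplane could replace $k$ or $l$, so there is none. Hence $k$ and $l$ are both present at a vertex $z$ of $h$. By Lemma \ref{test}, $k$ occurs in an axis of $B_h$ at $z$ and $l$ does not. So they cross, a contradiction.

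The product decomposition now follows from (C2). By Lemma \ref{test}, the members of $M$ present at a vertex of $h$ are those occurring in the $r-1$ axes of $B_h$ other than $u_h$. This describes the links.
\end{proof}

\begin{lemma}\label{overlap}
If $s\sim h$ and $t\perp h$, then $t\perp s$. Consequently, hyperplanes $h,k$ in the same class with $U_h\cap U_k\neq\emptyset$ satisfy $h\sim k$.
\end{lemma}

\begin{proof}
Let $X$ be the cubulation of $h$. Write $U_h\cap X=D\times h_N$, where $D=(0,1)\times h_M$. By density, this set contains points $p=(p_1,p_2)\in U_s$ and $q=(q_1,q_2)\in U_t$.

Near any point of $U_h\cap U_s\cap X$, the function $u_s$ is a combination of $X$-axes in $B_h$. By Lemma \ref{test}, it depends locally only on the factor $D$. The set of $v\in h_N$ with $u_s(p_1,v)=u_s(p)$ is therefore open as well as closed, and so it is all of $h_N$.

Near any point of $U_h\cap U_t\cap X$, the function $u_t$ is a combination of axes outside $B_h$, so it depends locally only on $h_N$. The same argument shows that $u_t$ is constant on $D\times\{q_2\}$.

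Thus $(p_1,q_2)$ lies in $U_h\cap U_s\cap U_t$. On this intersection $B_s=B_h$ is orthogonal to $B_t$, so $t\perp s$. By induction, $t\perp s'$ for every $s'$ in the class of $h$. Since $t\perp t$ is false, $t$ is not in that class.
\end{proof}

Fix a class $\J$. For a cubulation $X$, put $J=\J\cap W(X)$. Lemmas \ref{test} and \ref{overlap} give the following description.
\begin{itemize}
\item[$(*)$] If $s\in\J$ and $z\in U_s\cap X$, then the members of $J$ present at $z$ are exactly those occurring at $z$ in the $X$-axes of $B_s$.
\end{itemize}
In particular $J$ is nonempty. Pull back the metric of $X_J$ to $X$, and extend it continuously to a pseudometric $d_J$ on $Y$.

\begin{lemma}\label{canonical}
The pseudometric $d_J$ depends only on $\J$, and not on $X$.
\end{lemma}

\begin{proof}
For a piecewise linear path in $X$, call the length of its image in $X_J$ its \emph{$J$-length}. On $X$, the pseudometric $d_J$ is the infimum of $J$-lengths. Indeed, segments in cubes of $X_J$ lift by (C3), and consecutive lifts can be joined by geodesics of $J$-length zero by (C1).

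For $s\in\J$ and $x,y\in U_s$, put
\[
\rho_s(x,y)=\sup\{f(y)-f(x):f\in B_s,\ \|f\|\le1\}.
\]
We claim that if $x,y\in U_s\cap X$, then $[x,y]$ has $J$-length $\rho_s(x,y)$. Parametrize this geodesic by $[0,1]$. The slope of $f\in B_s$ along it is the constant $f(y)-f(x)$. On a linear piece with velocity $w$, expansion in $X$-axes and $(*)$ show that the functional taking $f$ to its slope has norm $(\sum_{k\in J}w_k^2)^{1/2}$. This proves the claim. By continuity, $d_J\le\rho_s$ on $U_s$.

Let $X'$ be another cubulation and $J'=\J\cap W(X')$. Let $\gamma:[0,1]\to X$ be a segment in a cube, of $J$-length $\ell$. Its image $\gamma^*$ in the completion of $X'_{J'}$ is a Lipschitz curve. If $\gamma(t)\in U_s$ for some $s\in J'$, then for $t'$ near $t$ the previous paragraph, applied to both cubulations, gives
\[
d_{J'}(\gamma(t),\gamma(t'))\le\rho_s(\gamma(t),\gamma(t'))=\ell\,|t-t'| .
\]
At every other time, all coordinates of $\gamma^*(t)$ are $0$ or $1$. By Lemma \ref{coarse}, distinct points of this kind are at distance at least $1$. So the metric speed of $\gamma^*$ vanishes at almost all of these other times.

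It follows that $\gamma^*$ has length at most $\ell$. Hence $d_{J'}\le d_J$ on $X$, and by density on $Y$. Now exchange $X$ and $X'$.
\end{proof}

We write $d_\J$ for this pseudometric, and $\Sigma_\J$ for the completion of the associated metric space. Every cubulation $X$ of $Y$ induces the cubulation $X_J$ of $\Sigma_\J$. Let $Z_\J$ be the set of cubulations obtained in this way. The stabilizer of $\J$ in $\Isom(Y)$ acts isometrically on $\Sigma_\J$ and preserves $Z_\J$.

\begin{proposition}\label{types}
For every class $\J$, one of the following holds.
\begin{enumerate}[\rm(a)]
\item The space $\Sigma_\J$ embeds isometrically in a Hilbert space.
\item The members of $Z_\J$ have dimension at most $2$, and the stabilizer of $\J$ acts on $Z_\J$ through a solvable group.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $X$, and let $r$ be the rank of $\J$. By Lemmas \ref{product} and \ref{overlap}, a hyperplane $h\in J$ becomes the complex $h_M$ in $X_J$. So every edge link of $X_J$ is a join of $r-1$ sets of one or two points. In particular $X_J$ has dimension $r$ when $r$ is finite. In that case it is complete and equals $\Sigma_\J$.

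\emph{Step 1: flat links.} Call a flag complex \emph{flat} if each vertex has at most one non-neighbor. Suppose that all vertex links of $X_J$ are flat. Then so are the links of all cubes, and every hyperplane present at a point of $X_J$ occurs in an axis there. Restriction of axes to nearby points is then bijective. Since $X_J$ is simply connected, all axes continue to global affine functions. Together they define an affine map to a Hilbert space which is isometric on small balls. Such a map is isometric, so (a) holds.

\emph{Step 2: rank one.} Here $X_J$ is a tree. If Step 1 does not apply, it has a branch point. In any member of $Z_\J$, the vertices are then the points at integer distance from this branch point. So $Z_\J$ has one element, and (b) holds.

\emph{Step 3: vertex links are connected if $r\ge2$.} The set $\Omega=\bigcup_{s\in\J}(U_s\cap X)$ is connected. For $z\in\Omega$, let $J(z)$ be the set of members of $J$ present at $z$. By $(*)$ and $r\ge2$, it is nonempty and connected in the crossing graph. For $z'$ near $z$ we have $J(z')\subset J(z)$. Hence all the sets $J(z)$ lie in one component, and the crossing graph of $J$ is connected. A vertex of $X_J$ with disconnected link would separate $X_J$, and would divide $J$ into two nonempty families with no crossings between them. So there is no such vertex.

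\emph{Step 4: rank at least three.} Let $L$ be a vertex link of $X_J$. It is connected, and the link $\lk a$ of each of its vertices $a$ is flat and connected. For $b\in\lk a$, let $T(b)$ be the set of non-neighbors of $a$ in $\lk b$. It has at most one element.

Suppose that $b,b'\in\lk a$ are adjacent and $a'\in T(b)$. The only non-neighbor of $a'$ in $\lk b$ is $a$, so $a'$ is adjacent to $b'$, and $a'\in T(b')$. Thus $T(b)$ is independent of $b$. Consequently at most one vertex $a'$ has graph distance $2$ from $a$, and if it exists then $\lk a\subset\lk a'$. By symmetry $\lk a'\subset\lk a$, so no vertex has distance $3$ from $a$. Hence $L$ is flat, and Step 1 applies.

\emph{Step 5: rank two.} Every edge lies in one or two squares, and the vertex links are cycles or paths, possibly infinite. If Step 1 does not apply, some vertex $o$ has as its link a cycle of length greater than $2\pi$ or a path of length greater than $\pi$. No point other than a vertex has such a space of directions. So $o$ is a vertex of every member of $Z_\J$.

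Let $R\subset\Sigma_\J$ be the set of points having a Euclidean disc as a neighborhood. It is dense, and it is connected because the vertex links are connected. In a small disc in $R$, each member of $Z_\J$ is the restriction of a unique unit square grid of the plane. The angle in $[0,\pi/4]$ between two such grids is locally constant, hence constant on $R$.

Suppose that this angle is zero for two members of $Z_\J$. In a small flat sector at $o$, their grids have the same directions and a common vertex, so they agree. By connectedness they agree throughout $R$, and the two cubulations are equal.

The angle is therefore a metric on $Z_\J$, invariant under the stabilizer of $\J$. Recording the directions of the grid at one point of $R$ embeds $Z_\J$ isometrically in the circle $\R/\frac\pi2\mathbb Z$. Every isometry of a subset of a circle extends to the circle. So the isometry group of $Z_\J$ is a quotient of a subgroup of $\mathrm O(2)$, and is solvable. This proves (b).
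\end{proof}

\section{Equivariant embeddings and fixed points}\label{sec-fixed}

A symmetric kernel $\eta$ that vanishes on the diagonal is \emph{conditionally negative} if $\sum_{i,j}c_ic_j\eta(x_i,x_j)\le0$ whenever $\sum_ic_i=0$. Squared distances in a Hilbert space have this property. Conversely, a conditionally negative kernel invariant under a group has the form $\|F(x)-F(y)\|^2$, where $F$ is equivariant for an affine isometric action on a real Hilbert space \cite[\S2.10 and Appendix C]{BHV}.

\begin{lemma}\label{average}
For every class $\J$, there is a conditionally negative kernel $\eta_\J$ on $\Sigma_\J$, invariant under the stabilizer of $\J$, such that
\[
\tfrac13\,\kappa_\zeta\le\eta_\J\le d_\J^{\,2}\qquad\text{for all }\zeta\in Z_\J .
\]
\end{lemma}

\begin{proof}
In case (a) of Proposition \ref{types}, take $\eta_\J=d_\J^{\,2}$ and use Lemma \ref{coarse}.

In case (b), solvable groups are amenable, so there is an invariant mean on the bounded functions on $Z_\J$. Let $\eta_\J(x,y)$ be the mean of $\zeta\mapsto\kappa_\zeta(x,y)$. This kernel is invariant and conditionally negative. Lemma \ref{coarse} gives $\psi(d_\J)\le\eta_\J\le d_\J^{\,2}$.

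In dimension at most $2$ we also have
\[
\kappa_\zeta(x,y)\le\sum_{h\in W(\zeta)}|u_h(x)-u_h(y)|\le\sqrt2\,d_\J(x,y).
\]
So it suffices to check that $\psi(t)\ge\frac13\min(t^2,\sqrt2\,t)$. For $t\le\sqrt2$, this follows from $\psi(t)=t^2/(1+\sqrt{1+t^2})$. For $t\ge\sqrt2$, it follows because $\psi(t)/t$ is increasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Let $Y=\overline X$. Choose one class in each $\Isom(Y)$-orbit, take the kernel of Lemma \ref{average} for it, and transport this kernel to the other classes in the orbit. Invariance under the stabilizer makes this well defined, and the bounds of the lemma are preserved. Pull all the kernels back to $Y$ and put
\[
\eta=\sum_\J\eta_\J .
\]

The sets $J=\J\cap W(X)$ partition $W(X)$. Hence $\kappa_X=\sum_\J\kappa_{X_J}$. The map from $X$ to the $\ell^2$-product of the $X_J$ is isometric on cubes, so $\sum_\J d_\J^{\,2}\le d^2$. Both relations pass to $Y$. With Lemmas \ref{coarse} and \ref{average}, they yield
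\[
\tfrac13\,\psi(d)\le\tfrac13\,\kappa_X\le\eta\le d^2 .
\]
Thus $\eta$ is finite. It is conditionally negative and $\Isom(Y)$-invariant, so it provides the required action and the map $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
By the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV}, a countable group $\Gamma$ has property (T) if and only if all its affine isometric actions on real Hilbert spaces have fixed points.

Suppose that $\Gamma$ has property (T) and acts isometrically on $\overline X$. The action on $\mathcal H$ given by Theorem \ref{embed} has bounded orbits. Since $F$ is equivariant and $\psi(t)\to\infty$ as $t\to\infty$, the orbits in $\overline X$ are bounded too. The circumcenter of an orbit is a fixed point \cite[II.2.8]{BH}.

Conversely, fix an orthonormal basis of a real Hilbert space. The finitely supported vectors, tiled by unit cubes, form a $\CAT$ cube complex whose completion is that Hilbert space. So the stated fixed point property implies property (T).
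\end{proof}

\section{Wang's invariant and the linear spectral gap}\label{sec-wang}

Let $G=(V,E)$ be a finite connected graph with at least one edge, and let $Y$ be a complete $\CAT$ space with more than one point. Wang \cite{W} defined
\[
\lambda_1(G,Y)=\inf_f\frac{\sum_{\{u,v\}\in E}d(f(u),f(v))^2}{\min_{p\in Y}\sum_{v\in V}\deg(v)\,d(f(v),p)^2},
\]
where $f$ ranges over the nonconstant maps $V\to Y$. For $Y=\R$ this is $\lambda_1(G)$, the smallest positive eigenvalue of the normalized Laplacian.

\begin{proof}[Proof of Corollary \ref{gap}]
By \cite[Proposition 6.3]{IN},
\[
(1-\delta(Y))\,\lambda_1(G)\le\lambda_1(G,Y)\le\lambda_1(G).
\]
For $Y=\overline X$, Theorem \ref{zero} makes the two bounds equal.
\end{proof}

\end{document}
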